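\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\E}{{\mathcal E}}
\renewcommand{\l}{\lambda}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Spectral cluster bounds]
{Sharp $L^p$ bounds on spectral clusters for Lipschitz\\
and H\"older metrics in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the best possible $L^p$ bounds on spectral clusters for Dirichlet
forms with $C^s$ coefficients, $0<s<2$, in every dimension and for every
$2\le p\le\infty$. There is no logarithmic loss, even at the critical
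exponent. For Lipschitz coefficients these are the bounds conjectured by
Koch, Smith and Tataru. The main step is to regularize the equation at a
scale determined by the height of the level set being estimated.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how fast the $L^p$ norms of spectrally localized
functions can grow when the coefficients of the operator are of class $C^s$,
$0<s<2$. Here $C^s$ means $C^{0,s}$ if $s\le 1$ and $C^{1,s-1}$ if $s>1$, so
that $s=1$ is the Lipschitz case.

Let $M$ be a compact manifold without boundary, of dimension $n\ge2$, with a
smooth volume form. Let $a$ be a field of positive definite quadratic forms
on $T^*(M)$, and let $\rho$ be a positive function. A solution of
$$
\dv(a\,d\phi)+\l^2\rho\,\phi=0
$$
is an eigenfunction of frequency $\l$. A {\it spectral cluster} of frequency
$\l\ge2$ is a linear combination of eigenfunctions whose frequencies lie in
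$[\l-1,\l]$. Put
$$
\gamma(p)=n\bigl(\tfrac12-\tfrac1p\bigr)-\tfrac12\,,\qquad
p_n=\tfrac{2(n+1)}{n-1}\,.
$$
For smooth coefficients, Sogge \cite{So} proved that clusters satisfy the
sharp bound $\|f\|_{L^p}\lesssim\l^{\gamma(p)}\|f\|_{L^2}$ for $p\ge p_n$.
Smith \cite{Sm1} extended this to $C^{1,1}$ coefficients. The examples of
Grieser \cite{Gr}, Smith--Sogge \cite{SmSo1} and Koch--Smith--Tataru
\cite{KST1} show that it fails for $s<2$. In that case the sharp exponents
for $2\le p\le p_n$ and for $p=\infty$ were found in \cite{Sm2} ($s\ge1$)
and \cite{KST1} ($s<1$).

The range $p_n<p<\infty$ is harder, because it involves the flow of energy
over distances on which the coefficients are far from $C^{1,1}$. For $n=2$
and $s=1$, Koch, Smith and Tataru \cite{KST2} obtained the bound
$(\log\l)^{p-6}\l^{\gamma(p)+\frac1{3p}2^{(6-p)/2}}$ for $p=6,8,10,\ldots$\;
In \cite{KST3} they reached the sharp bound for $p>8$, and came within a
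power of $\log\l$ of it for $6<p\le8$; the loss at $p=8$ is $(\log\l)^{3/2}$.
For $n\ge3$ and $s=1$ they obtained the exponent $\gamma(p)$ when
$p>\frac{6n-2}{n-1}$, the conjectured range being $p\ge\frac{2(n+2)}{n-1}$.
For $s\ne1$ the sharp bounds in the intermediate range have also remained
open; see the account in \cite{CNS}. We prove the following.

\begin{theorem}\label{main}
Let $n\ge 2$ and $0<s<2$, and suppose that $a,\rho\in C^s$. Set
$$
\kappa=\min\bigl(s,\tfrac2s-1\bigr)\,,\qquad p_*=\frac{2(n+1+\kappa)}{n-1}\,.
$$
Then every spectral cluster $f$ of frequency $\l$ satisfies
$\|f\|_{L^p(M)}\le C\l^{\sigma(p)}\|f\|_{L^2(M)}$, where
$$
\sigma(p)=\begin{cases}
\bigl(\frac{2(n-1)}{2+s}+(1-s)_+\bigr)\bigl(\frac12-\frac1p\bigr)\,,
&2\le p\le p_*\,,\\[4pt]
\gamma(p)+\frac12(1-s)_+\,,&p_*\le p\le\infty\,.
\end{cases}
$$
The constant depends only on $M$, $s$, and the $C^s$ norms and lower bounds
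of $a$ and $\rho$.
\end{theorem}

For $s=1$ we have $p_*=\frac{2(n+2)}{n-1}$, and Theorem \ref{main} is the
full conjecture of \cite{KST3}, endpoint included. In particular
$\|f\|_{L^8}\lesssim\l^{1/4}\|f\|_{L^2}$ in two dimensions.

The exponent $\sigma(p)$ cannot be lowered, in the class of $C^s$
coefficients, for any $p$. This is known for $p\le p_n$ and $p=\infty$, by
the examples of \cite{So}, \cite{SmSo1} and \cite{KST1}. An improvement at
some $p\in(p_n,p_*]$ would give one at $p_n$, by interpolation with $L^2$.
An improvement at some $p\ge p_*$ would give one at $p=\infty$, by
\eqref{heat} below.

As in Smith--Sogge \cite{SmSo2}, a smooth form on a manifold with boundary
can be reflected in geodesic normal coordinates. This gives a Lipschitz form
on the double, and Dirichlet and Neumann clusters extend to odd and even
clusters. Hence we obtain the following.

\begin{corollary}
For smooth coefficients on a compact manifold with smooth boundary,
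Dirichlet and Neumann clusters satisfy
$\|f\|_{L^p}\lesssim\l^{\gamma(p)}\|f\|_{L^2}$ for
$p\ge\frac{2(n+2)}{n-1}$.
\end{corollary}

For $n\ge5$ this improves on the range $p\ge4$ of \cite{SmSo2}. For $n\ge 3$
it does not reach the range $p\ge\frac{6n+4}{3n-4}$ proposed there for this
special type of singularity.

In the proof we treat one coordinate as time, leaving $m=n-1$ space
variables. A solution of unit energy can reach height $\mu^{m/2}$ only if its
frequencies spread over a distance $\mu$. To measure the set where it does
so, we smooth the coefficients at scale $\mu^{-1}$, and work on time
intervals short enough that the error is harmless. The smoothed flow
localizes energy to infinite order, and a $TT^*$ argument gives the weak type
bound at $p_*$. To sum over $\mu$ we show that a large level set requires
energy to split apart in space at a corresponding scale. A given portion of
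energy can do this at only a few scales at a time.

Smoothing the coefficients on short time intervals goes back to Tataru
\cite{Ta} and, for this problem, Smith \cite{Sm2}. The principle that
localization to a larger angle persists for a longer time is the basis of
\cite{KST2} and \cite{KST3}, and Lemma \ref{crossings} is a relative of the
bush counting argument of \cite{KST3}. Its use of the product $u\otimes u$
was suggested by interaction Morawetz estimates, as in \cite{PV}. Lemma
\ref{broad} is a version of the broad--narrow decomposition of
Bourgain--Guth \cite{BG}, and Lemma \ref{packet} is a phase space
localization estimate of the type found in Koch--Tataru \cite{KT}.

Section \ref{sec:flow} contains the energy flow estimates, and Section
\ref{sec:level} the weak type bound. In Section \ref{sec:angle} we decompose
the level sets according to angle. Sections \ref{sec:conc} and
\ref{sec:overlap} give two different bounds on the pieces, which are combined
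in Section \ref{sec:proof}.

We end this section by reducing Theorem \ref{main} to an estimate for a first
order equation. We write $\|\cdot\|$ for the $L^2$ norm, and set
$$
m=n-1\,,\qquad R=\l^{-(1-s)_+}\,.
$$
Then $\l^{\sigma(p_*)}=\l^{(1+\kappa)/p_*}R^{-1/2}$, and
$\l^{\sigma(p)}=\l^{n(\frac12-\frac1p)}(\l R)^{-1/2}$ for $p\ge p_*$.

Let $\mathcal L=-\rho^{-1}\dv a\,d$. The standard heat kernel bounds for
uniformly elliptic forms (see \cite[Chapter 2]{Da}) state that
\begin{equation}\label{heat}
\|e^{-\l^{-2}\mathcal L}\|_{L^{p_1}\to L^{p_2}}\lesssim
\l^{n(\frac1{p_1}-\frac1{p_2})}\,,\qquad 1\le p_1\le p_2\le\infty\,.
\end{equation}
Every cluster is the image under $e^{-\l^{-2}\mathcal L}$ of a cluster of
comparable norm. So it suffices to write each cluster with $\|f\|=1$ as
\begin{equation}\label{split}
f=f'+f''\,,\qquad \|f'\|_{L^{p_*}}\lesssim\l^{\sigma(p_*)}\,,\qquad
\|f''\|\lesssim(\l R)^{-1}\,.
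\end{equation}
Indeed, \eqref{heat} then gives Theorem \ref{main} for $p\ge p_*$, and
interpolation with $L^2$ gives the rest. From now on $p=p_*$, so that
$\frac12mp=m+2+\kappa$.

After a partition of unity and a linear change of coordinates, we may assume
that $a-I$ and $\rho-1$ are bounded in $C^s(\R^n)$ and uniformly small, and
that
$$
\dv(a\,df)+\l^2\rho f=\dv g_1+g_2\,,\qquad
\|f\|+\|g_1\|+\l^{-1}\bigl(\|df\|+\|g_2\|\bigr)\lesssim1\,.
$$
Let $q(y,\zeta)=\langle a(y)\zeta,\zeta\rangle-\l^2\rho(y)$. Suppose that
$\Lambda\ge\l$, and that $\theta(y,\zeta)$ is supported in
$|\zeta|\lesssim\Lambda$ with
$|\partial_\zeta^\beta\theta|\lesssim\Lambda^{-|\beta|}$. Then
\begin{equation}\label{freeze}
\|(\theta q)(y,D)f\|\lesssim\Lambda R^{-1}\,.
\end{equation}
To see this, freeze $y$ and write
$$
q(y,D)f=\dv\bigl((a-a(y))\,df-g_1\bigr)+\l^2(\rho-\rho(y))f-g_2\,.
$$
Apply the multiplier $\theta(y,D)$ and evaluate at $y$. The coefficients are
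H\"older continuous of order $\min(s,1)$, so Schur's test gives
\eqref{freeze}.

If $\Theta(\zeta)$ is a cutoff at scale $\Lambda$ on whose support
$|q|\approx\Lambda^2$, we take $\theta=\Lambda^2\Theta/q$ and find that
$\|\Theta(D)f\|\lesssim(\Lambda R)^{-1}$. Summing over $\Lambda=2^k\l$, the
frequencies outside a thin shell about $|\zeta|=\l$ may be put into $f''$.
There remain finitely many terms $\Theta(D)f$, where after a rotation $\Theta$
is supported within $c\l$ of $(\l,0)$. Here $c$ is a small constant.

Write $y=(t,x)$ and $\zeta=(\zeta_1,\xi)$. On the support of $\Theta$ we factor
$q=q_0\cdot(\zeta_1+h_0(t,x,\xi))$ with $q_0\approx\l$. The function $h_0/\l$
depends smoothly on $(a,\rho,\xi/\l)$, and $h_0=-\sqrt{\l^2-|\xi|^2}$ in the
flat case. Let $b$ be the product of $h_0+\l-|\xi|^2/2\l$ and a cutoff
in $\xi$ which equals $1$ for $|\xi|\le c\l$ and vanishes for $|\xi|\ge2c\l$.
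Then $b$ is real, continuous in $t$, and supported in $|\xi|\le\l$. If first
$c$, and then $a-I$ and $\rho-1$, are small enough, we have
\begin{equation}\label{symbol}
h=\frac{|\xi|^2}{2\l}+b\,,\qquad
\|\partial_\xi^\beta b(t,\cdot\,,\xi)\|_{C^s}\lesssim\l^{1-|\beta|}\,,\qquad
\tfrac12\le\l\,\partial_\xi^2h\le2\,.
\end{equation}
Let $P=D_t+h^w(t,x,D_x)$, in the Weyl quantization. By Schur's test $b^w$ is
bounded, and $b^w-b(t,x,D_x)$ has norm $O(R^{-1})$. Thus $P$ generates a
unitary flow on $L^2(\R^m)$. By \eqref{freeze} with $\theta=\l\Theta/q_0$, the
function $u=e^{-i\l t}\Theta(D)f$ satisfies
$\|u\|+R\|Pu\|\lesssim1$ on $\R^n$.

Fix $\Phi\in C_0^\infty(\{|\xi|<1\})$ with $0\le\Phi\le1$ and $\Phi=1$ for
$|\xi|\le\frac12$.

\begin{theorem}\label{first}
Let $h$ be as in \eqref{symbol}, and let $I_0$ be an interval of length $R$.
If $Pu=0$ on $I_0\times\R^m$ and $\|u(t)\|=1$, then
$$
\int_{I_0}\int_{\R^m}|\Phi(D_x/\l)u|^p\,dx\,dt\lesssim\l^{1+\kappa}\,.
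$$
\end{theorem}

For $u=e^{-i\l t}\Theta(D)f$, Theorem \ref{first} and Duhamel's formula give
$$
\|u\|_{L^p(I_0\times\R^m)}\lesssim\l^{(1+\kappa)/p}R^{-1/2}
\bigl(\|u\|_{L^2(I_0\times\R^m)}+R\|Pu\|_{L^2(I_0\times\R^m)}\bigr)\,.
$$
Summing over disjoint intervals $I_0$ yields \eqref{split}. It remains to
prove Theorem \ref{first}.

\section{Energy flow}\label{sec:flow}

For $\mu>0$ define
$$
T(\mu)=R\,(\mu/\l)^\kappa\,,\qquad \mu_0=\l^{\frac2{2+s}}\,,\qquad
\text{so that}\quad \l^{-1}\mu^2\,T(\mu)=(\mu/\mu_0)^{2+\kappa}\,.
$$
In this section $\mu_0\le\mu\le\l$ and $T=T(\mu)$. Then
$\l\mu^{-s}\le T^{-1}$. Indeed, equality holds if $s\le1$; if $s>1$, equality
holds at $\mu_0$ and $\kappa<s$.

Let $b_\mu$ be the convolution of $b$ in $x$ with an even, nonnegative, smooth,
compactly supported approximate identity at scale $\mu^{-1}$. Define $h_\mu$
and $P_\mu$ accordingly, and let $S_\mu(t,t')$ be the unitary flow of $P_\mu$.
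The symbol $h_\mu$ satisfies \eqref{symbol}, and
\begin{equation}\label{bmu}
\begin{gathered}
|\partial_\xi^\beta(b-b_\mu)|\lesssim T^{-1}\l^{-|\beta|}\,,\qquad
|\partial_x\partial_\xi^\beta b_\mu|\lesssim T^{-1}\l^{1-|\beta|}\,,\\
|\partial_x^\alpha\partial_\xi^\beta b_\mu|\lesssim
T^{-1}\mu^{|\alpha|}\l^{-|\beta|}\quad\text{if}\quad|\alpha|\ge2\,.
\end{gathered}
\end{equation}
We also have
\begin{equation}\label{force}
|\partial_xb_\mu(t,x,\xi)-\partial_xb_\mu(t,y,\xi)|\lesssim
T^{-1}\bigl(\mu+\l T^{-1}|x-y|\bigr)\,.
\end{equation}
For $s\le1$ this holds because $|\partial_xb_\mu|\lesssim\l\mu^{1-s}=\mu/T$.
For $s>1$ we use $\l|x-y|^{s-1}\le\l r^{s-1}(1+|x-y|/r)$ with $r=T\mu/\l$, for
which $\l r^{s-1}=\mu/T$. With $k_\l(x)=\l^m\langle\l x\rangle^{-m-1}$, the
first bound in \eqref{bmu} gives the pointwise estimate
\begin{equation}\label{error}
|(P-P_\mu)w|\lesssim T^{-1}\,k_\l*|w|\,.
\end{equation}

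\begin{lemma}\label{rays}
Let $(\Delta x,\Delta\xi)$ be the difference of two bicharacteristics of
$h_\mu$, and let $|t-t'|\le T$. There is a symmetric matrix $H$, with
$\frac12\le H\le2$, such that
$$
\Delta\xi(t)=\Delta\xi(t')+O(\mathcal R)\,,\qquad
\Delta x(t)=\Delta x(t')+\frac{t-t'}\l\bigl(H\Delta\xi(t')+O(\mathcal R)\bigr)\,,
$$
where $\mathcal R=T^{-1}|t-t'|\bigl(\mu+|\Delta\xi(t')|\bigr)+\l T^{-1}|\Delta x(t')|$.
\end{lemma}

\begin{proof}
Let $\mathsf d=\mu+|\Delta\xi|+\l T^{-1}|\Delta x|$. By \eqref{symbol},
\eqref{bmu} and \eqref{force},
$$
|\Delta\dot\xi|\lesssim T^{-1}\mathsf d\,,\qquad
\l\,\Delta\dot x=H(t)\Delta\xi+O(\l T^{-1}|\Delta x|)\,,
$$
with $\frac12\le H(t)\le2$. Gronwall's inequality gives
$\mathsf d(t)\lesssim\mathsf d(t')$, and therefore
$|\Delta\xi(t)-\Delta\xi(t')|+\l T^{-1}|\Delta x(t)|\lesssim\mathcal R$.
Now integrate the equation for $\Delta x$.
\end{proof}

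Given $r\ge\mu^{-1}$ and $z=(y,\eta)\in\R^{2m}$, let $X=(x-y)/r$ and
$\Xi=(D-\eta)/\mu$. Let $\|f\|_{N,z}$ be the sum of $\|Zf\|$ over all products
$Z$ of at most $N$ components of $X$ and $\Xi$. We call $f$ an
$(r,\mu)$-{\it packet at $z$ of size $A$} if $\|f\|_{N,z}\le C_NA$ for all
$N$, with constants that are uniform in all parameters. By Sobolev embedding
such a packet satisfies
\begin{equation}\label{decay}
\|f\|_{L^2(B(x,2r))}+\mu^{-\frac m2}|f(x)|\lesssim
A\,\langle(x-y)/r\rangle^{-N}\,.
\end{equation}
If $f'$ is a packet at $(y',\eta')$ of size $A'$, then $X-X'$ and $\Xi-\Xi'$
are constants. Inserting their powers into the inner product shows that
\begin{equation}\label{orth}
|\langle f,f'\rangle|\lesssim
AA'\bigl(1+r^{-1}|y-y'|+\mu^{-1}|\eta-\eta'|\bigr)^{-N}.
\end{equation}

\begin{lemma}\label{packet}
Let $\l\mu^{-2}\le\tau\le T$ and $r=\tau\mu/\l$, and let $z(t)$ be a
bicharacteristic of $h_\mu$. If $|t-t'|\le\tau$, then $S_\mu(t,t')$ maps
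$(r,\mu)$-packets at $z(t')$ to $(r,\mu)$-packets at $z(t)$ of the same size.
\end{lemma}

\begin{proof}
Center $X$ and $\Xi$ at $z(t)$. Up to factors of $\pm i$, the commutators
$[P_\mu,X]$ and $[P_\mu,\Xi]$ have Weyl symbols
$$
r^{-1}\bigl(\partial_\xi h_\mu-\partial_\xi h_\mu(t,z(t))\bigr)\,,\qquad
\mu^{-1}\bigl(\partial_xh_\mu-\partial_xh_\mu(t,z(t))\bigr)\,.
$$
By \eqref{symbol}, \eqref{bmu}, \eqref{force} and $r\mu\ge1$, these lie in the
class of symbols $q$ with
$$
|\partial_x^\alpha\partial_\xi^\beta q|\lesssim
\tau^{-1}\mu^{|\alpha|-|\beta|}\bigl(1+|X|+|\Xi|\bigr)\,,
$$
where $X$ and $\Xi$ also denote the corresponding symbols. This class is
preserved by commutation with $X$ and $\Xi$, which act on symbols as multiples
of $r^{-1}\partial_\xi$ and $\mu^{-1}\partial_x$.

Dividing by $1+|X|^2+|\Xi|^2$, we write
$q=q_0+\sum(q_jX_j+q_j'\Xi_j)$, where the coefficients obey the same bounds
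without the weight. We have
$(q_jX_j)^w=q_j^wX_j+\frac i{2r}(\partial_{\xi_j}q_j)^w$, and similarly for
$\Xi_j$. The Calder\'on--Vaillancourt theorem, rescaled by $\mu$, then gives
$\|q^wf\|\lesssim\tau^{-1}\|f\|_{1,z(t)}$.

If $Z$ is a product of at most $N$ factors, we expand $[P_\mu,Z]$ and move each
$q^w$ to the left. This yields
$\|[P_\mu,Z]f\|\lesssim\tau^{-1}\|f\|_{N,z(t)}$. The flow is unitary and
preserves the Schwartz class, so Gronwall's inequality completes the proof.
\end{proof}

Fix a real $\varphi\in C_0^\infty((-1,1)^m)$ with
$\sum_{k\in\Z^m}\varphi(\cdot-k)^2=1$. A {\it bump at $(\omega,\nu)$} is a
function $\psi(\xi)$, supported in the cube $|\xi-\omega|_\infty\le\nu$, with
$|\partial^\alpha\psi|\le C_\alpha\nu^{-|\alpha|}$ for all $\alpha$. The
$C_\alpha$ are fixed large constants depending only on $\varphi$ and $\Phi$.
Given $\psi$ and $x$, define $e_x$ by $\psi(D)f(x)=\langle f,e_x\rangle$, so
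that $\|e_x\|\lesssim\nu^{m/2}$. If $\nu\ge\mu$, a partition of unity at
frequency scale $\mu$ gives
\begin{equation}\label{test}
e_x=\sum_\eta e_{x,\eta}\,,\qquad\eta\in\mu\Z^m\,,\quad
|\eta-\omega|_\infty\le2\nu\,.
\end{equation}
Here $e_{x,\eta}$ is an $(r,\mu)$-packet at $(x,\eta)$ of size $\mu^{m/2}$, for
every $r\ge\mu^{-1}$.

\begin{lemma}\label{kernel}
There is $c_0\in(0,1)$ with the following property. Let $\nu=L\mu$ with
$L\ge1$, let $\l\mu^{-2}\le|t-t'|\le c_0T$, and put $r=|t-t'|\mu/\l$. Then
$v=S_\mu(t',t)e_x$ satisfies
$$
\|v\|_{L^\infty}\lesssim\mu^m\,,\qquad
\sup_y\|v\|_{L^2(B(y,2r))}\lesssim\mu^{\frac m2}\,,\qquad
\|v\|_{L^2(\R^m\setminus B^*)}\lesssim\mu^{\frac m2}\,,
$$
where $B^*$ is a ball of radius $CLr$. The constants are independent of $L$. In
particular,
\begin{equation}\label{disp}
\|S_\mu(t,t')\|_{L^1\to L^\infty}\lesssim\mu^m\,,\qquad
\l\mu^{-2}\le|t-t'|\le c_0T\,.
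\end{equation}
\end{lemma}

\begin{proof}
By \eqref{test} and Lemma \ref{packet}, $v$ is a sum of $O(L^m)$ packets of
size $\mu^{m/2}$, with spatial centers $y_\eta$. If $c_0$ is small, Lemma
\ref{rays} shows that $|y_\eta-y_{\eta'}|\approx r\mu^{-1}|\eta-\eta'|$.
Summing \eqref{decay} over $\eta$ gives the first two bounds. Choose $B^*$ to
contain each ball $B(y_\eta,Lr)$. Every packet then has norm
$O(L^{-N}\mu^{m/2})$ outside $B^*$, which gives the third bound. For
\eqref{disp}, take $\psi=\Phi(\xi/\nu)$ and let $\nu\to\infty$.
\end{proof}

\section{Level set estimates}\label{sec:level}

For an interval $I$, set
$$
|||w|||_I=\|w\|_{L^\infty(I,L^2)}+\|Pw\|_{L^1(I,L^2)}\,.
$$

\begin{lemma}\label{level}
There is a constant $C_0$ such that, if $0<\mu\le\l$ and $|||w|||_I\le1$, then
$$
\int_I\int_{|w|>C_0\mu^{m/2}}|w|^2\,dx\,dt\lesssim
\l\mu^{-2}\Bigl(1+\frac{|I|}{T(\mu)}\Bigr)\,.
$$
\end{lemma}

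\begin{proof}
If $\mu<\mu_0$ the right side exceeds $|I|$, and there is nothing to prove.
Otherwise we subdivide $I$, and assume that $|I|\le c_0T(\mu)$. Then
$\|P_\mu w\|_{L^1L^2}\lesssim1$ by \eqref{error}. Let $F$ be the restriction of
$w$ to the set where $|w|>C_0\mu^{m/2}$. Duhamel's formula gives
$$
\|F\|_{L^2}^2=\int_I\langle w,F\rangle\,dt\lesssim
\sup_{t'\in I}\,\Bigl\|\int_{t\in I,\,t>t'}S_\mu(t',t)F(t)\,dt\,\Bigr\|\,.
$$
The square of the last norm is at most
$\iint|\langle S_\mu(t_2,t_1)F(t_1),F(t_2)\rangle|\,dt_1dt_2$. We use unitarity
where $|t_1-t_2|\le\l\mu^{-2}$, and \eqref{disp} elsewhere, to obtain
$$
\|F\|_{L^2}^2\lesssim\l^{\frac12}\mu^{-1}\|F\|_{L^2}+\mu^{\frac m2}\|F\|_{L^1}\,.
$$
Since $\mu^{m/2}\|F\|_{L^1}\le C_0^{-1}\|F\|_{L^2}^2$, the last term is absorbed
when $C_0$ is large.
\end{proof}

For the solution $u$ of Theorem \ref{first}, Lemma \ref{level} with $I=I_0$
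gives
$$
\mu^{\frac{mp}2}\,\bigl|\{|u|>C_0\mu^{\frac m2}\}\bigr|\lesssim\l^{1+\kappa}\,.
$$
This is the weak type form of the theorem. The rest of the paper is devoted to
summing it over $\mu$.

From now on $\nu$ takes the values $2^{-j}\l$, $j\ge0$. For $\omega\in\nu\Z^m$,
let $\M_\omega f(x)$ be the supremum of $|\psi(D)f(x)|$ over all bumps $\psi$
at $(\omega,\nu)$, and let $\M^\nu f=\sup_\omega\M_\omega f$. These operators
act in $x$, and $\M^\nu f\lesssim k_\nu*|f|$. So $\M^\nu$ is bounded on $L^2$
and on $L^\infty$, and $\|\M^\nu f\|_{L^\infty}\lesssim\nu^{m/2}\|f\|$.

\begin{corollary}\label{maximal}
If $0<\mu\le\nu$, $|I|\le T(\mu)$ and $|||w|||_I\lesssim1$, then
$$
\bigl|\{(t,x)\in I\times\R^m:\M^\nu w>\mu^{\frac m2}\}\bigr|\lesssim
\l\,\mu^{-m-2}\,|||w|||_I^{2+\frac4m}\,.
$$
\end{corollary}

\begin{proof}
Let $A=|||w|||_I$, and define $\mu_1\gtrsim\mu$ by $CA\mu_1^{m/2}=\mu^{m/2}$,
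with $C$ a large constant. If $\mu_1>\l$ the set is empty. Otherwise Lemma
\ref{level} gives $w=w'+w''$, with $|w''|\le C_0A\mu_1^{m/2}$ and
$$
\|w'\|_{L^2}^2\lesssim A^2\l\mu_1^{-2}\approx\l\mu^{-2}A^{2+\frac4m}\,.
$$
Then $\M^\nu w''\le\frac12\mu^{m/2}$, and we apply Chebyshev's inequality to
$\M^\nu w'$.
\end{proof}

\section{The angular decomposition}\label{sec:angle}

Let $K=100\sqrt m$. Call $\omega,\omega'\in\nu\Z^m$ a {\it separated pair} if
$K\nu\le|\omega-\omega'|\le3K\nu$, and define
$$
\B^\nu f(x)=\sup\,\min\bigl(\M_\omega f(x),\M_{\omega'}f(x)\bigr)\,,
$$
the supremum being taken over separated pairs.

\begin{lemma}\label{broad}
For every $\nu_*=2^{-J}\l$ with $J\ge0$,
$$
|\Phi(D/\l)f(x)|\lesssim\nu_*^{\frac m2}\|f\|+
\sum_{\nu_*\le\nu\le\l}\B^\nu f(x)\,.
$$
\end{lemma}

\begin{proof}
Fix $x$, and let $\nu_j=2^{-j}\l$. Starting from $\Phi_0=\Phi(\xi/\l)$, we
construct functions $0\le\Phi_j\le1$ whose supports have diameter at most
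$(K+2\sqrt m)\nu_j$.

Given $\Phi_j$, put $\nu=\nu_{j+1}$ and
$\chi_\omega=\varphi((\xi-\omega)/\nu)^2$. The points $\omega\in\nu\Z^m$ with
$\chi_\omega\Phi_j\ne0$ form a set of diameter at most $3K\nu$. Select those
for which $\M_\omega f(x)>\B^\nu f(x)$. No two selected points form a separated
pair, so they lie within $K\nu$ of each other. Let $\Phi_{j+1}$ be the sum of
$\chi_\omega\Phi_j$ over the selected $\omega$. It has the required support
property.

The function $\Phi_j$ is a product of factors with values in $[0,1]$, which
are smooth at the scales $\nu_0,\ldots,\nu_j$. By the Leibniz rule,
$|\partial^\alpha\Phi_j|\lesssim(\sum_{i\le j}\nu_i^{-1})^{|\alpha|}
\lesssim\nu_j^{-|\alpha|}$, with constants depending only on $\alpha$,
$\varphi$ and $\Phi$. Thus each $\chi_\omega\Phi_j$ is a bump at $(\omega,\nu)$,
and
$$
|(\Phi_j-\Phi_{j+1})(D)f(x)|\lesssim\B^\nu f(x)\,.
$$
Sum over $j<J$, and use $|\Phi_J(D)f(x)|\lesssim\nu_*^{m/2}\|f\|$.
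\end{proof}

Let $u$ be as in Theorem \ref{first}. Let $C_1\ge3$ and $L_0$ be large
constants, to be fixed in the next two sections. For $L\ge L_0$ and
$L^{3/4}\mu_0\le\nu\le\l$, put
$$
\mu=\nu/L\,,\qquad T=T(\mu)\,,\qquad
E_{\nu,L}=\bigl\{(t,x)\in I_0\times\R^m:\B^\nu u>C_1\mu^{\frac m2}\bigr\}\,.
$$
When $L$ is fixed, sums over $\nu$ are restricted to this range. Theorem
\ref{first} will follow from the next estimate, which is summed over all
scales and also gains a power of $L$.

\begin{proposition}\label{key}
There is $\epsilon_0>0$ such that, for all $L\ge L_0$,
$$
\sum_\nu\,(\nu/L)^{\frac{mp}2}\,|E_{\nu,L}|\lesssim L^{-\epsilon_0}\l^{1+\kappa}\,.
$$
\end{proposition}

Fix $L$. For each $\nu$, partition $I_0$ into intervals $I$ of equal length,
between $\frac12c_0T$ and $c_0T$, and set
$$
V(I)=\l^{-1}\mu^{m+2}\,\bigl|E_{\nu,L}\cap(I\times\R^m)\bigr|\,.
$$
Corollary \ref{maximal} gives $V(I)\lesssim1$. Since
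$\mu^{mp/2}=\mu^{m+2}\l^\kappa T/R$, Proposition \ref{key} is equivalent to
\begin{equation}\label{goal}
\sum_\nu\sum_I|I|\,V(I)\lesssim L^{-\epsilon_0}R\,.
\end{equation}

\section{Concentration estimates}\label{sec:conc}

Our first bound on $V(I)$ is summable in $\nu$, but has no gain in $L$. It
expresses the fact that energy which is concentrated in isolated small balls
does not contribute to $E_{\nu,L}$.

\begin{lemma}\label{active}
There are functions $A_\nu(t)\ge0$ with $\sum_\nu A_\nu(t)\lesssim(\log L)^2$
for every $t\in I_0$, such that each interval $I$ at scale $\nu$ satisfies
$$
V(I)\lesssim\Bigl(\frac1{|I|}\int_IA_\nu(t)\,dt\Bigr)^{1+\frac2m}.
$$
\end{lemma}

\begin{proof}
There are $O(\log L)$ values of $\nu$ with $\mu<L^m\mu_0$, and for these we take
$A_\nu=1$. Assume now that $\mu\ge L^m\mu_0$.

The density $G=|u|^2+(k_\l*|u|)^2$ does not depend on $\nu$, and
$\int G(t,x)\,dx\lesssim1$. By \eqref{error},
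\begin{equation}\label{dominate}
|u|+T\,|P_\mu u|\lesssim G^{\frac12}\,.
\end{equation}
Define
$$
r_-=L^{-m-1}T\mu/\l\,,\qquad r_+=L^2T\mu/\l\,,\qquad
G_\pm(t,y)=\int_{B(y,r_\pm)}G(t,x)\,dx\,.
$$
Call $(t,y)$ {\it active} at scale $\nu$ if $G_+\ge\max(L^{-m},2G_-)$ there. Let
$A_\nu(t)$ be the integral of $G(t,\cdot)$ over the active points.

For fixed $(t,y)$, the function
$$
r\mapsto\log\max\Bigl(\tfrac12L^{-m},\int_{B(y,r)}G(t,x)\,dx\Bigr)
$$
is nondecreasing, with total variation $O(\log L)$. If $(t,y)$ is active at
scale $\nu$, it increases by at least $\log2$ on $[r_-,r_+]$. As $\nu$ varies,
these intervals have overlap $O(\log L)$. So each point is active at
$O((\log L)^2)$ scales, which proves the bound on $\sum A_\nu$.

For $t\in I$, we average Duhamel's formula over the initial time:
$$
u(t)=\frac1{|I|}\int_I\Bigl(S_\mu(t,t_1)u(t_1)+
i\int_{t_1}^tS_\mu(t,t')P_\mu u(t')\,dt'\Bigr)dt_1\,.
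$$
Let $w$ be given by the same formula, with $u$ and $P_\mu u$ on the right
multiplied by the indicator function of the active set. By \eqref{error} and
\eqref{dominate},
$$
|||w|||_I\lesssim\frac1{|I|}\int_IA_\nu^{\frac12}\,dt
\le\Bigl(\frac1{|I|}\int_IA_\nu\,dt\Bigr)^{\frac12}.
$$
We claim that $\M^\nu(u-w)\le C\mu^{m/2}$ on $I\times\R^m$, with $C$ independent
of $L$. Taking $C_1\ge C+1$, the lemma then follows from Corollary
\ref{maximal} applied to $w$.

Let $\psi$ be a bump at $(\omega,\nu)$, and let $v(t')=S_\mu(t',t)e_x$. By
\eqref{dominate},
\begin{equation}\label{inactive}
|\psi(D)(u-w)(t,x)|\lesssim\frac1{|I|}\int_I
\int_{(t',y)\text{ inactive}}G(t',y)^{\frac12}\,|v(t',y)|\,dy\,dt'\,.
\end{equation}
Since $\|v(t')\|\lesssim L^{m/2}\mu^{m/2}$, the times with
$|t-t'|\le L^{-m}|I|$ contribute $O(\mu^{m/2})$.

Fix any other $t'$. We have $T\ge L^{2m}\l\mu^{-2}$, so for large $L_0$ Lemma
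\ref{kernel} applies. Moreover $r\ge r_-$ in that lemma, and $B^*$ has radius
at most $r_+/4$. We show that the inner integral in \eqref{inactive} is
$O(\mu^{m/2})$. For the part outside $B^*$ this follows from Lemma
\ref{kernel}.

If $G_+<L^{-m}$ at some point of $B^*$, then $\int_{B^*}G<L^{-m}$, and $B^*$
contributes at most $L^{-m/2}\|v(t')\|\lesssim\mu^{m/2}$. Otherwise
$G_+<2G_-$ at every inactive point of $B^*$. Suppose that two such points
$y,y'$ had disjoint balls of radius $r_-$. Then
$$
G_-(y)+G_-(y')\le\min\bigl(G_+(y),G_+(y')\bigr)
<2\min\bigl(G_-(y),G_-(y')\bigr)\,,
$$
which is impossible. Thus the inactive points of $B^*$ lie in one ball of
radius $2r_-\le2r$. On that ball $v(t')$ has norm $O(\mu^{m/2})$, by Lemma
\ref{kernel}. This proves the claim.
\end{proof}

\section{Overlap estimates}\label{sec:overlap}

Our second bound gains a power of $L$, except on intervals where two
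substantial portions of energy cross each other. We then show that such
intervals are rare.

Here we smooth the symbol at a frequency between $\mu$ and $\nu$. Set
$$
\tilde\mu=L^{\frac14}\mu\,,\qquad
\tilde T=T(\tilde\mu)=L^{\frac\kappa4}T\,,\qquad
\tilde r=\tilde T\tilde\mu/\l\,,\qquad\ell=T\nu/\l\,,\qquad
\tilde S=S_{\tilde\mu}\,.
$$
Then $\mu_0\le\tilde\mu\le\l$, and Lemma \ref{packet} applies with
$\tau=\tilde T$. In this section packets are $(\tilde r,\tilde\mu)$-packets,
and bicharacteristics are those of $h_{\tilde\mu}$. We measure distance in
phase space by
$$
\dist\bigl((y,\eta),(y',\eta')\bigr)=\ell^{-1}|y-y'|+\nu^{-1}|\eta-\eta'|\,.
$$
Since $\tilde r\le L^{-1/2}\ell$ and $\tilde\mu=L^{-3/4}\nu$, it follows from
\eqref{orth} that packets of size $1$ at $z$ and $z'$ satisfy
\begin{equation}\label{far}
|\langle f,f'\rangle|\lesssim\bigl(L\dist(z,z')\bigr)^{-N}
\qquad\text{if}\quad\dist(z,z')\ge1\,.
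\end{equation}
Suppose that two bicharacteristics are at distance $O(1)$ at time $t'$, and that
$|t-t'|\le2L^{\kappa/8}T$. Then Lemma \ref{rays} gives
\begin{equation}\label{straight}
\begin{split}
\Delta\xi(t)&=\Delta\xi(t')+O(L^{-\frac\kappa8}\nu)\,,\\
\Delta x(t)&=\Delta x(t')+\frac{t-t'}\l
\bigl(H\Delta\xi(t')+O(L^{-\frac\kappa8}\nu)\bigr)\,.
\end{split}
\end{equation}
Let $t_I$ be the left endpoint of $I$. By \eqref{error} and the energy
inequality, for any interval $J\subset I_0$ containing $t_I$,
\begin{equation}\label{approx}
|||u-\tilde S(\cdot\,,t_I)u(t_I)|||_J\lesssim|J|/\tilde T\,.
\end{equation}

Let $\Gamma=\tilde r\Z^m\times\tilde\mu\Z^m$. A set of diameter $O(1)$ contains
$O(L^{2m})$ points of $\Gamma$. For $z=(y,\eta)\in\Gamma$ and
$\Omega\subset\Gamma$, define
$$
Q_z=\varphi\Bigl(\frac{x-y}{\tilde r}\Bigr)
\varphi\Bigl(\frac{D-\eta}{\tilde\mu}\Bigr)\,,\qquad
Q_\Omega=\sum_{z\in\Omega}Q_z^*Q_z\,,\qquad
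\E_I(\Omega)=\langle Q_\Omega u(t_I),u(t_I)\rangle\,.
$$
Then $Q_\Gamma$ is the identity, so $0\le Q_\Omega\le1$ and
$\|Q_\Omega u(t_I)\|^2\le\E_I(\Omega)$. Each $Q_z^*Q_zu(t_I)$ is a packet at $z$
of size $1$.

Put $\epsilon=\kappa/32$. We call $I$ a {\it crossing interval} if there are
sets $\Omega,\Omega'\subset\Gamma$ with
$\E_I(\Omega),\E_I(\Omega')\ge L^{-\epsilon}$, such that
\begin{equation}\label{cross}
|y-y'|\le8K\ell\,,\quad\tfrac12K\nu\le|\eta-\eta'|\le4K\nu
\qquad\text{for all }(y,\eta)\in\Omega\,,\;(y',\eta')\in\Omega'\,.
\end{equation}

\begin{lemma}\label{nocross}
If $I$ is not a crossing interval, then $V(I)\lesssim L^{-2\epsilon/m}$.
\end{lemma}

\begin{proof}
For $\zeta\in\ell\Z^m\times\nu\Z^m$, let $\Omega_\zeta$ be the set of points of
$\Gamma$ within distance $10\sqrt m$ of $\zeta$. These sets have bounded
overlap, so $\sum_\zeta\E_I(\Omega_\zeta)\lesssim1$. Define
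$$
w_*(t)=u(t)-\tilde S(t,t_I)u(t_I)\,,\qquad
w_\zeta(t)=\tilde S(t,t_I)Q_{\Omega_\zeta}u(t_I)\,.
$$
By \eqref{approx} and \eqref{error}, $|||w_*|||_I\lesssim L^{-\kappa/4}$ and
$|||w_\zeta|||_I^2\lesssim\E_I(\Omega_\zeta)$.

Let $(t,x)\in E_{\nu,L}$ with $t\in I$. Choose a separated pair
$\omega,\omega'$ for which $\M_\omega u$ and $\M_{\omega'}u$ both exceed
$C_1\mu^{m/2}$ at $(t,x)$. Follow the bicharacteristics through $(x,\omega)$ and
$(x,\omega')$ from time $t$ back to $t_I$. Choose
$\zeta,\zeta'\in\ell\Z^m\times\nu\Z^m$ within distance $\sqrt m$ of their
endpoints. By \eqref{straight}, for large $L_0$ the endpoints satisfy
$$
|\Delta x|\le(6K+1)\ell\,,\qquad(K-1)\nu\le|\Delta\xi|\le(3K+1)\nu\,.
$$
Hence $\Omega_\zeta$ and $\Omega_{\zeta'}$ satisfy \eqref{cross}. As $I$ is not
a crossing interval, we may assume that $\E_I(\Omega_\zeta)<L^{-\epsilon}$.

Let $\psi$ be a bump at $(\omega,\nu)$. Apply \eqref{test} at scale $\tilde\mu$,
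followed by Lemma \ref{packet} and \eqref{straight}. We find that
$\tilde S(t_I,t)e_x$ is a sum of $O(L^m)$ packets of size $\tilde\mu^{m/2}$,
centered within distance $8\sqrt m$ of $\zeta$. By \eqref{far}, for large $L_0$,
$$
|\psi(D)(u-w_*-w_\zeta)(t,x)|\le\sum_{z\notin\Omega_\zeta}
\bigl|\langle Q_z^*Q_zu(t_I),\tilde S(t_I,t)e_x\rangle\bigr|\le\mu^{\frac m2}\,.
$$
Since $C_1\ge3$, one of $\M^\nu w_*$ and $\M^\nu w_\zeta$ exceeds $\mu^{m/2}$ at
$(t,x)$. Corollary \ref{maximal} now gives
$$
V(I)\lesssim L^{-\frac\kappa2}+
\sum_{\zeta:\,\E_I(\Omega_\zeta)<L^{-\epsilon}}\E_I(\Omega_\zeta)^{1+\frac2m}
\lesssim L^{-\frac{2\epsilon}m}\,.\qedhere
$$
\end{proof}

\begin{lemma}\label{crossings}
The total length of the crossing intervals, summed over all $\nu$, is
$O(L^{-\kappa/16}R)$.
\end{lemma}

\begin{proof}
Fix $t\in I_0$. Let $\mathcal C_\nu(t)$ be the set of crossing intervals at
scale $\nu$ with $|t-t_I|\le L^{\kappa/8}T$. For $I\in\mathcal C_\nu(t)$ choose
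$\Omega_I,\Omega'_I$ as in the definition, and put
$$
f_I=\E_I(\Omega_I)^{-\frac12}\,\tilde S(t,t_I)Q_{\Omega_I}u(t_I)\,.
$$
Define $f'_I$ in the same way from $\Omega'_I$. Each of these functions has norm
at most $1$, and is a sum of $O(L^{2m})$ packets of size $L^{\epsilon/2}$. By
\eqref{approx},
$$
\langle u(t),f_I\rangle=\E_I(\Omega_I)^{\frac12}+O(L^{-\frac\kappa8})\,,
$$
and likewise for $f'_I$. So for large $L_0$ the functions $U=u(t)\otimes u(t)$
and $F_I=f_I\otimes f'_I$ on $\R^{2m}$ satisfy
$|\langle U,F_I\rangle|\ge\frac14L^{-\epsilon}$.

Let $\Pi_\nu$ be the Fourier projection on $L^2(\R^{2m})$ to the set
$\frac18K\nu\le|\xi-\xi'|\le8K\nu$. By \eqref{cross} and \eqref{straight}, the
frequency centers of a packet of $f_I$ and a packet of $f'_I$ differ by between
$\frac14K\nu$ and $5K\nu$. Since $\tilde\mu=L^{-3/4}\nu$, we get
$\|F_I-\Pi_\nu F_I\|\lesssim L^{-N}$, and therefore
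\begin{equation}\label{lower}
|\langle\Pi_\nu U,F_I\rangle|\ge\tfrac18L^{-\epsilon}\,.
\end{equation}

Next let $I,J\in\mathcal C_\nu(t)$ with $|t_I-t_J|\ge200\,T$. Transport
$\Omega_I$ and $\Omega'_I$ along bicharacteristics from $t_I$ to $t_J$. By
\eqref{cross} and \eqref{straight}, a point of the first image and a point of
the second satisfy
$$
|\Delta x|\ge\frac{|t_I-t_J|}\l\cdot\frac{K\nu}8-8K\ell\ge17K\ell\,.
$$
For $\Omega_J$ and $\Omega'_J$, on the other hand, $|\Delta x|\le8K\ell$. So
either the first image is at distance at least $1$ from $\Omega_J$, or the
second is at distance at least $1$ from $\Omega'_J$. As $\tilde S$ is unitary,
we may compute $\langle f_I,f_J\rangle$ and $\langle f'_I,f'_J\rangle$ at time
$t_J$. By Lemma \ref{packet} and \eqref{far}, one of them is $O(L^{-N})$. Thus
$|\langle F_I,F_J\rangle|\lesssim L^{-N}$.

There are $O(L^{\kappa/8})$ intervals in $\mathcal C_\nu(t)$, so the Gram matrix
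of the $F_I$ has bounded row sums. Bessel's inequality and \eqref{lower} give
$$
\#\mathcal C_\nu(t)\lesssim L^{2\epsilon}\|\Pi_\nu U\|^2\,.
$$
The projections $\Pi_\nu$ have bounded overlap and $\|U\|=1$. Consequently
$\sum_\nu\#\mathcal C_\nu(t)\lesssim L^{2\epsilon}$.

Finally we integrate over $t\in I_0$. Since $L^{\kappa/8}T\le\tilde T\le R$, a
crossing interval $I$ at scale $\nu$ belongs to $\mathcal C_\nu(t)$ for a set of
$t$ of measure at least $L^{\kappa/8}|I|$. The total length is therefore
$O(L^{2\epsilon-\kappa/8}R)=O(L^{-\kappa/16}R)$.
\end{proof}

\section{Proof of Theorem \ref{first}}\label{sec:proof}

We first prove \eqref{goal}, and with it Proposition \ref{key}. Since
$V(I)\lesssim1$, the crossing intervals contribute $O(L^{-\kappa/16}R)$, by
Lemma \ref{crossings}. For any other interval, Lemmas \ref{active} and
\ref{nocross} give
$$
V(I)=V(I)^{\frac2{m+2}}\,V(I)^{\frac m{m+2}}\lesssim
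L^{-\frac{4\epsilon}{m(m+2)}}\,\frac1{|I|}\int_IA_\nu\,dt\,.
$$
These intervals thus contribute
$O\bigl(L^{-\frac{4\epsilon}{m(m+2)}}(\log L)^2R\bigr)$. This proves
\eqref{goal} with $\epsilon_0=\frac{2\epsilon}{m(m+2)}$.

Now let $\delta=\epsilon_0/(mp)$, so that $\delta<\frac13$. Put
$L_k=2^{(1+\delta)k}$, and fix $k_0$ with $2^{k_0}\ge L_0$. Write
$\tilde u=\Phi(D_x/\l)u$, and let $\beta$ run over the values
$2^{-i}\l\ge\mu_0$, $i\ge0$. For $k\ge k_0$ and $\nu=2^k\beta\le\l$ we have
$$
\nu\ge L_k^{3/4}\mu_0\,,\qquad\nu/L_k=2^{-\delta k}\beta\,.
$$
Suppose that $(t,x)$ lies in none of the corresponding sets
$E_{2^k\beta,L_k}$. Then Lemma \ref{broad}, or Bernstein's inequality if
$2^{k_0}\beta>\l$, yields
$$
|\tilde u(t,x)|\lesssim(2^{k_0}\beta)^{\frac m2}+
\sum_{k\ge k_0}(2^{-\delta k}\beta)^{\frac m2}\,.
$$
Hence $|\tilde u(t,x)|\le C_2\beta^{m/2}$ for a constant $C_2$. By Proposition
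\ref{key},
\begin{align*}
\sum_\beta\beta^{\frac{mp}2}\bigl|\{|\tilde u|>C_2\beta^{\frac m2}\}\bigr|
&\le\sum_{k\ge k_0}2^{\frac12\delta kmp}
\sum_\nu(\nu/L_k)^{\frac{mp}2}|E_{\nu,L_k}|\\
&\lesssim\l^{1+\kappa}\sum_{k\ge k_0}2^{-\frac12\epsilon_0k}
\lesssim\l^{1+\kappa}\,.
\end{align*}
Since $|\tilde u|\lesssim\l^{m/2}$, this bounds the integral of $|\tilde u|^p$
over the set where $|\tilde u|>C_2(2\mu_0)^{m/2}$. On the remaining set we use
$\|\tilde u(t)\|\le1$, and the integral is at most a constant times
$$
\mu_0^{\frac m2(p-2)}R=\mu_0^{2+\kappa}R=\l^{1+\kappa}\,.
$$
This completes the proof of Theorem \ref{first}, and hence of Theorem
\ref{main}.\qed

\begin{thebibliography}{10}

\bibitem{BG} J. Bourgain and L. Guth,
{\em Bounds on oscillatory integral operators based on multilinear estimates},
Geom. Funct. Anal. {\bf 21} (2011), 1239--1295.

\bibitem{CNS} J.-C. Cuenin, N. N. Nguyen and X. Su,
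{\em Spectral cluster bounds for orthonormal functions on manifolds with
nonsmooth metrics}, arXiv:2505.05904.

\bibitem{Da} E. B. Davies,
{\em Heat kernels and spectral theory}, Cambridge University Press, 1989.

\bibitem{Gr} D. Grieser,
{\em $L^p$ bounds for eigenfunctions and spectral projections of the Laplacian
near concave boundaries}, Thesis, UCLA, 1992.

\bibitem{KST1} H. Koch, H. Smith and D. Tataru,
{\em Sharp $L^q$ bounds on spectral clusters for H\"older metrics},
Math. Res. Lett. {\bf 14} (2007), 77--85.

\bibitem{KST2} H. Koch, H. Smith and D. Tataru,
{\em Subcritical $L^p$ bounds on spectral clusters for Lipschitz metrics},
Math. Res. Lett. {\bf 15} (2008); arXiv:0709.2764.

\bibitem{KST3} H. Koch, H. Smith and D. Tataru,
{\em Sharp $L^p$ bounds on spectral clusters for Lipschitz metrics},
Amer. J. Math. {\bf 136} (2014); arXiv:1207.2417.

\bibitem{KT} H. Koch and D. Tataru,
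{\em Dispersive estimates for principally normal pseudodifferential operators},
Comm. Pure Appl. Math. {\bf 58} (2005), 217--284.

\bibitem{PV} F. Planchon and L. Vega,
{\em Bilinear virial identities and applications},
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 261--290.

\bibitem{Sm1} H. Smith,
{\em Spectral cluster estimates for $C^{1,1}$ metrics},
Amer. J. Math. {\bf 128} (2006), 1069--1103.

\bibitem{Sm2} H. Smith,
{\em Sharp $L^2\to L^q$ bounds on spectral projectors for low regularity
metrics}, Math. Res. Lett. {\bf 13} (2006), 967--974.

\bibitem{SmSo1} H. Smith and C. Sogge,
{\em On Strichartz and eigenfunction estimates for low regularity metrics},
Math. Res. Lett. {\bf 1} (1994), 729--737.

\bibitem{SmSo2} H. Smith and C. Sogge,
{\em On the $L^p$ norm of spectral clusters for compact manifolds with
boundary}, Acta Math. {\bf 198} (2007), 107--153.

\bibitem{So} C. Sogge,
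{\em Concerning the $L^p$ norm of spectral clusters for second order elliptic
operators on compact manifolds}, J. Funct. Anal. {\bf 77} (1988), 123--138.

\bibitem{Ta} D. Tataru,
{\em Strichartz estimates for second order hyperbolic operators with nonsmooth
coefficients III}, J. Amer. Math. Soc. {\bf 15} (2002), 419--442.

\end{thebibliography}
\end{document}
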